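# Small hyperbolic volume forces small Heegaard genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guzman and Shalen proved that a closed orientable hyperbolic 3-manifold of volume at most 3.69 has $\dim H_1(M;\mathbb F_2)\le 7$. We raise the volume bound to 5.6 and strengthen the conclusion: the Heegaard genus is at most 7. The bound 7 therefore also holds for the rank of $\pi_1(M)$ and for homology over every field. We obtain further bounds at larger volumes, and show that a non-Haken $M$ has Heegaard genus less than $\frac2\pi\operatorname{vol}M+6$. The proof uses an explicit sweepout and minimal surfaces of index one.

## 1. Introduction

Throughout, $M$ is a closed, connected, orientable hyperbolic 3-manifold. Incompressible surfaces are closed, connected, embedded, orientable and of positive genus. We write $\operatorname{Hg}$ for Heegaard genus and $V_{\rm oct}=3.66\ldots$ for the volume of the regular ideal octahedron. For every field $\mathbb K$,
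$$\dim H_1(M;\mathbb K)\le \operatorname{rank}\pi_1(M)\le \operatorname{Hg}(M).$$

### Previous results

To my knowledge, the best known bounds on mod 2 homology at small volume are the following (see the introduction of [DS2]).

| $\operatorname{vol}M\le$ | $\dim H_1(M;\mathbb F_2)\le$ | Source |
|---|---|---|
| $1.22$ | 3 | Agol–Culler–Shalen [ACS] |
| $V_{\rm oct}/2$ | 4 | DeBlois–Shalen [DS2] |
| $3.08$ | 5 | Culler–Shalen [CS] |
| $3.69$ | 7 | Guzman–Shalen [GS] |
| $3.77$ | 10 | Guzman–Shalen [GS] |

The first line holds for all primes. For arbitrary volume, $\dim H_1(M;\mathbb F_p)<168.602\operatorname{vol}M$ by [GS1], and [GS2] lowers the coefficient to slightly below 158 for $p=2$.

A group is *$k$-free* if all its subgroups of rank at most $k$ are free. By [GS], $\operatorname{vol}M>3.57$ if $\pi_1(M)$ is 4-free, and $\operatorname{vol}M>3.77$ if it is 5-free.

### New results

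**Theorem A.**

1. If $\operatorname{vol}M\le 2.1$, then $\operatorname{Hg}(M)\le5$.
2. If $\operatorname{vol}M\le 5.6$, then $\operatorname{Hg}(M)\le7$.
3. If $\operatorname{vol}M\le 6.89$, then $\operatorname{Hg}(M)\le9$.
4. If $\operatorname{vol}M<2V_{\rm oct}=7.32\ldots$, then $\dim H_1(M;\mathbb F_2)\le 9$.

Part 2 improves both the hypothesis and the conclusion of the main theorem of [GS]. Parts 3 and 4 do the same for the last line of the table.

The constant 3.69 was significant because the set of hyperbolic volumes below it has order type at least $\omega^2$. There is a three-cusped manifold of volume $5.33\ldots$, so the set of volumes below 5.6 has order type at least $\omega^3$.

Theorem A comes from a statement valid at all volumes. Put
$$V_1=2.1,\qquad V_2=5.6,\qquad V_n=\pi n\quad(n\ge3).$$

**Theorem B.** Let $n\ge1$ be an integer with $\operatorname{vol}M\le V_n$. Then either $\operatorname{Hg}(M)\le 2n+3$, or $M$ contains an incompressible surface of genus at most $n$.

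**Corollary C.**

1. If $M$ is non-Haken, then $\operatorname{Hg}(M)<\frac2\pi\operatorname{vol}M+6$.
2. If $\pi_1(M)$ is $(2n+3)$-free, then $\operatorname{vol}M>V_n$. In particular, 7-free gives $\operatorname{vol}M>5.6$ and 9-free gives $\operatorname{vol}M>3\pi$.

We do not improve the first three lines of the table, the $k$-free bounds for $k\le6$, or the linear bound for general Haken manifolds.

### Method

We sweep out $M$ by surfaces of small area. This yields minimal surfaces of index at most one and small area, hence of small genus. From these we assemble a Heegaard splitting.

The genus bound for index-one surfaces is the classical Hersch–Yang–Yau argument [YY]. Mazet and Rosenberg [MR] combined it with Heegaard splittings to bound from below the areas of minimal surfaces in hyperbolic 3-manifolds. We use Guaraco's Allen–Cahn approach to min-max [Gu], with the multiplicity-one theorem of Chodosh and Mantoulidis [CM]. We also draw on nested sweepouts as in Chambers–Liokumovich [CL], order-preserving flows as in Matano [Ma], and the local minimisation argument of Kohn–Sternberg [KS]. The main new steps are Lemma 3.1 and Proposition 4.1.

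## 2. The width

Let $W(s)=\frac14(1-s^2)^2$ and $\sigma=\int_{-1}^1\sqrt{2W}$. Given a Riemannian metric $g$ on $M$, define for $u\in H^1(M)$
$$e_\varepsilon(u)=\frac1\sigma\Big(\frac\varepsilon2|\nabla u|^2+\frac{W(u)}\varepsilon\Big),\qquad E_\varepsilon(u)=\int_M e_\varepsilon(u).$$
For small $\varepsilon$, this energy measures the area of the interface between $\{u\approx1\}$ and $\{u\approx-1\}$. Write $\vee$ and $\wedge$ for maximum and minimum. These operations are continuous on $H^1$, and
$$E_\varepsilon(u\vee v)+E_\varepsilon(u\wedge v)=E_\varepsilon(u)+E_\varepsilon(v).\tag{1}$$

A *monotone path* is a continuous path $t\mapsto u_t$ in $H^1(M)$ with $u_s\le u_t$ for $s\le t$. Define the *width* $w(M,g)$ as the infimum of the numbers $L$ such that, for all sufficiently small $\varepsilon$, some monotone path from the constant $-1$ to the constant $1$ has $E_\varepsilon\le L$ throughout. For the hyperbolic metric we write $w(M)$.

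Changing the metric by a $\lambda$-bilipschitz factor changes all energies by a factor of at most $\lambda^5$. So $w(M,g)$ is continuous in $g$.

Theorem B is the combination of two propositions.

**Proposition 2.1.** If $\operatorname{vol}M\le V_n$, then $w(M)<2\pi n$.

**Proposition 2.2.** If $w(M)<2\pi n$ and $M$ has no incompressible surface of genus at most $n$, then $\operatorname{Hg}(M)\le2n+3$.

## 3. Bounding the width by the volume

A ball of radius $\rho$ in $\mathbb H^3$ has boundary area, volume and equatorial disc area
$$A(\rho)=4\pi\sinh^2\rho,\qquad B(\rho)=\pi(\sinh2\rho-2\rho),\qquad D(\rho)=2\pi(\cosh\rho-1).$$
Let $\gamma$ be a shortest closed geodesic in $M$, and let $l$ be its length.

**Lemma 3.1.** Suppose $\alpha>0$, $0<\rho\le l/2$, and
$$\operatorname{vol}M<\frac{\sqrt{\alpha^2+\pi^2l^2}-\pi l}{2}+\alpha\,\frac{B(\rho)}{A(\rho)}.\tag{2}$$
Then $w(M)<\alpha+D(\rho)$.

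The idea is to grow a tube about $\gamma$ while its area is at most $\alpha$. The remaining volume is then so small that, whenever the area is at least $\alpha$, adding a random ball of radius $\rho$ lowers the area on average. Such a ball can be added sector by sector, at a temporary cost of only two half-discs.

*Proof.* Inequality (2) survives a small decrease of $\alpha$ and $\rho$. So it suffices to prove $w(M)\le\alpha+D(\rho)$ when $\rho<l/2$. Write $E=E_\varepsilon$ and $e=e_\varepsilon$. All terms $o(1)$ refer to $\varepsilon\to0$ and are uniform in the functions, points and angles chosen below.

Put $r=\varepsilon^{2/3}$. By cutting off $-\tanh\frac{s-r/2}{\sqrt2\,\varepsilon}$, choose a smooth nonincreasing function $\psi$, equal to $1$ on $(-\infty,0]$ and to $-1$ on $[r,\infty)$, such that
$$j:=\sigma^{-1}\big(\tfrac\varepsilon2\psi'^2+W(\psi)/\varepsilon\big)\quad\text{satisfies}\quad j=O(1/\varepsilon),\qquad \int j=1+o(1).$$
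For compact $K\subset M$ put $b_{K,t}=\psi(d(\cdot,K)-t)$ and $b_K=b_{K,0}$. Then $b_{K,-r}=-1$. The function $b_{K,t}$ is nondecreasing in $K$ and $t$. It depends continuously in $H^1$ on $t$ and on $K$ in the Hausdorff metric, by dominated convergence. If $K$ has measure zero, the coarea formula gives
$$E(b_{K,t})=\int_0^\infty j(s-t)\,\operatorname{area}\{d(\cdot,K)=s\}\,ds.\tag{3}$$

**Step 1: the tube.** Let $2\pi\lambda(s)$ be the measure of the set of unit normals to $\gamma$ whose geodesics minimise distance to $\gamma$ up to time $s$. Then $\lambda$ is nonincreasing and $\lambda\le l$. The function $v(s)=\operatorname{vol}\{d(\cdot,\gamma)\le s\}$ satisfies, for almost every $s$,
$$v'(s)=2\pi\lambda(s)\sinh s\cosh s,\qquad v(s)\ge\pi\lambda(s)\sinh^2s.$$
Hence the area $v'(s)$ of the level set satisfies $v'^2\le4v(v+\pi l)$.

The first term on the right of (2) is the positive root $v_0$ of $4v_0(v_0+\pi l)=\alpha^2$. Choose $t_0$ with $v(t_0)=\min(v_0,\operatorname{vol}M)$. Put $T=\{d(\cdot,\gamma)\le t_0\}$ and $U=M\setminus T$.

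By (3), the monotone path $b_{\gamma,t}$, $-r\le t\le t_0$, has energy at most $\alpha+o(1)$. It ends at a function equal to 1 on $T$. By (2),
$$A(\rho)\operatorname{vol}U<\alpha B(\rho).\tag{4}$$

**Step 2: lowering the energy.** We claim that there is $c>0$ with the following property for all small $\varepsilon$.

> If $|u|\le1$, $u=1$ on $T$ and $E(u)\ge\alpha$, then there is a monotone path starting at $u$, with values in $[-1,1]$ and energy at most $E(u)+D(\rho)+o(1)$, whose endpoint has energy at most $E(u)-c$.

Assume $\rho+r<l/2$, so that balls of radius $\rho+r$ are embedded. For $q\in M$ let $K^q$ be the closed ball of radius $\rho$ about $q$. Consider the signed measure
$$\mu_q=\big(\mathbf 1_U\,e(b_{K^q})-\mathbf 1_{K^q}\,e(u)\big)\,d\!\operatorname{vol}.$$
By Fubini's theorem,
$$\int_M\mu_q(M)\,dq=(A(\rho)+o(1))\operatorname{vol}U-B(\rho)E(u).$$
By (4), there is a point $q$ with $\mu_q(M)\le-c$, where $c>0$ is independent of $u$ and $\varepsilon$.

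In the ball of radius $\rho+r$ about $q$, let $\theta$ be the angle about a fixed diameter. Let $\Lambda_\theta$ be the closed wedge of angles in $[0,\theta]$. We can choose the origin of the angle so that
$$\mu_q(\Lambda_\theta)\le0\qquad(0\le\theta\le2\pi).\tag{5}$$
This is the usual cycle lemma. Extend the continuous function $m(\theta)=\mu_q(\Lambda_\theta)$ by $m(\theta+2\pi)=m(\theta)+\mu_q(M)$, and move the origin to a point where $m|_{[0,2\pi]}$ is maximal.

Put $K_\theta=K^q\cap\Lambda_\theta$. Thus $K_0$ is a half-disc and $K_{2\pi}=K^q$. Our path is
$$u\vee b_{K_0,t}\quad(-r\le t\le0),\qquad\text{followed by}\qquad u\vee b_{K_\theta}\quad(0\le\theta\le2\pi).$$
On the first part, (1) and (3) bound the energy by $E(u)+D(\rho)+o(1)$.

On the second part, $u\vee b_{K_\theta}=1$ on $T\cup K_\theta$, and $b_{K_\theta}=b_{K^q}$ on $\Lambda_\theta$. Therefore
$$E(u\vee b_{K_\theta})\le\int_{M\setminus K_\theta}e(u)+\int_Ue(b_{K_\theta})\le E(u)+\mu_q(\Lambda_\theta)+\int_{M\setminus\Lambda_\theta}e(b_{K_\theta}).\tag{6}$$

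To estimate the last integral, let $\theta>0$ and let $x\notin\Lambda_\theta$ lie within distance $r$ of $K_\theta$. A nearest point of $K_\theta$ to $x$ lies on one of the two half-discs bounding the sector.

- If it is interior to a half-disc, then $x$ lies on the normal pointing away from the sector. The two half-discs have total area $D(\rho)$, so these points contribute at most $D(\rho)\cosh^2r\int j=D(\rho)+o(1)$.
- Otherwise $x$ is within $r$ of the boundary curve of a half-disc. These points have volume $O(r^2)$ and contribute $O(r^2/\varepsilon)=o(1)$.

With (5), this gives the bound along the path. At $\theta=2\pi$ the last integral in (6) vanishes, so the endpoint has energy at most $E(u)-c$. This proves the claim.

**Step 3: iteration.** Fix $\eta>0$. Cover $M$ by finitely many balls, with centres $p_1,\dots,p_k$ and a radius $\tau$ satisfying $A(\tau)<\eta$. Start with the path of Step 1. For $i=1,\dots,k$ in turn, extend the path from its current endpoint $u$ as follows.

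- Apply Step 2 repeatedly until $E(u)<\alpha$. This takes finitely many applications.
- Then follow $u\vee b_{\{p_i\},t}$ for $-r\le t\le\tau$. By (1) and (3), the energy stays below $\alpha+\eta$ for small $\varepsilon$.

The resulting monotone path ends at the constant 1. For small $\varepsilon$, its energy is at most $\alpha+D(\rho)+2\eta$. Let $\eta\to0$. ∎

*Proof of Proposition 2.1.* Put $\rho_1=\log\frac53$ and $\rho_n=\log2$ for $n\ge2$, so that $\cosh\rho_n$ is $\frac{17}{15}$ or $\frac54$ respectively. Set
$$\rho=\min(\rho_n,l/2),\qquad a=2n-2(\cosh\rho-1),\qquad \beta=\frac{B(\rho)}{A(\rho)}=\frac{\sinh2\rho-2\rho}{4\sinh^2\rho}.$$
With $\alpha=\pi a$ we have $\alpha+D(\rho)=2\pi n$. By Lemma 3.1 it suffices to show
$$G:=\frac{\sqrt{a^2+l^2}-l}2+a\beta>\frac{V_n}\pi.$$
Note that $V_1/\pi<0.669$ and $V_2/\pi<1.783$.

*Case 1: $\rho=\rho_n$.* In a packing of $\mathbb H^3$ by congruent balls, each ball fills less than $0.854$ of its Voronoi cell [Bö, BF]. Applying this to the lifts of an open ball of radius $l/2$ gives
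$$\sinh l-l\le0.854\,V_n/\pi.$$
This bounds $l$ from above. Since $G$ decreases in $l$, we obtain:

| $n$ | $\sinh l-l<$ | $l<$ | $a$ | $\beta>$ | $G>$ |
|---|---|---|---|---|---|
| 1 | 0.571 | 1.5 | 26/15 | 0.164 | 0.68 |
| 2 | 1.523 | 1.963 | 7/2 | 0.2172 | 1.785 |
| 3 | 2.563 | 2.3 | 11/2 | 0.2172 | 3.02 |

For $n\ge4$, the inequality $l^3/6\le0.854\,n$ gives $l\le0.685\,n$. As $a=2n-\frac12$,
$$G>\tfrac12(a-l)+0.217\,a\ge1.0915\,n-0.3585>n.$$

*Case 2: $\rho=l/2\le\rho_n$.* Now $G=\sqrt{\rho^2+a^2/4}-\rho+a\beta$. We have
$$\beta=\frac{\int_0^\rho\sinh^2s\,ds}{\sinh^2\rho}\ge\frac{\int_0^\rho\sinh^2s\cosh s\,ds}{\sinh^2\rho\cosh\rho}=\frac{\tanh\rho}3.$$
On $[0,\log2]$, concavity of $\tanh$ and convexity of $\cosh$ give $\beta\ge0.288\rho$ and $a/2\ge n-0.361\rho$.

- If $n=1$, then $a\ge\frac{26}{15}$ and $a\beta\ge\frac25\rho$. By Cauchy–Schwarz, $\sqrt{\rho^2+a^2/4}\ge\frac35\rho+\frac25a$. So $G\ge\frac25a>0.69$.
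- If $n=2$, then $a\ge\frac72$ and $a\beta\ge\rho$. So $G\ge\sqrt{\rho^2+a^2/4}\ge\frac5{13}\rho+\frac{12}{13}(2-0.361\rho)>1.84$.
- If $n\ge3$, then $a\ge\frac{11}2$ and $a\beta\ge1.58\rho$. So $G\ge n-1.361\rho+1.58\rho>n$. ∎

## 4. A nested family of minimal surfaces

A metric is *bumpy* if no closed immersed minimal surface has a nonzero Jacobi field. Bumpy metrics are $C^\infty$-dense [Wh]. In this section $g$ is bumpy and $L>w(M,g)$.

A *minimal domain* is a compact codimension-zero submanifold $\Omega\subset M$ with minimal boundary. It may be disconnected, empty or all of $M$. Its *index* is the Morse index of $\partial\Omega$. A domain or critical point is *stable* if its index is zero.

For $Z\subset M$, let $P(Z)$ be its perimeter, and let $\chi_Z$ equal $1$ on $Z$ and $-1$ elsewhere. Let $\mathcal D$ be the set of minimal domains of index at most 1 and perimeter at most $L$.

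We use four known facts. In the first two, $\varepsilon_i\to0$.

**(F1)** (Modica [Mo].) A uniformly bounded sequence $u_i$ with $E_{\varepsilon_i}(u_i)$ bounded has a subsequence converging in $L^1$ to some $\chi_Z$. Whenever $u_i\to\chi_Z$, we have $P(Z)\le\liminf E_{\varepsilon_i}(u_i)$. For every smooth domain $Z$ there are $z_i\to\chi_Z$ with $|z_i|\le1$ and $E_{\varepsilon_i}(z_i)\to P(Z)$.

**(F2)** (Chodosh–Mantoulidis [CM, Corollary 6.1], with [HT].) Let $u_i$ be critical points of $E_{\varepsilon_i}$ with bounded energy and index at most $k$. Along a subsequence, $u_i\to\chi_\Omega$ in $L^1$ and $E_{\varepsilon_i}(u_i)\to P(\Omega)$, where $\Omega$ is a minimal domain of index at most $k$.

**(F3)** (Sharp's compactness theorem [Sh], with bumpiness.) The set $\mathcal D$ is finite.

**(F4)** (Inauen–Marchese [IM].) If $Z$ is a minimal domain with strictly stable boundary, there is $\delta>0$ such that $P(Z')>P(Z)$ whenever $0<\|\chi_{Z'}-\chi_Z\|_{L^1}\le\delta$. By bumpiness, this applies to every stable minimal domain.

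**Proposition 4.1.** There is a chain $\varnothing=\Omega_0\subsetneq\Omega_1\subsetneq\dots\subsetneq\Omega_p=M$ in $\mathcal D$ with the following property. For each $k$, exactly one stable minimal domain $Z$ satisfies $\Omega_{k-1}\subseteq Z\subseteq\Omega_k$, and it is $\Omega_{k-1}$ or $\Omega_k$.

No bound is imposed on the perimeter of $Z$.

*Proof.* **Step 1: a nondegenerate functional.** Fix a small $\varepsilon$. The map
$$H^4(M)\to H^2(M),\qquad u\mapsto\sigma^{-1}\big(-\varepsilon\Delta u+W'(u)/\varepsilon\big)$$
is smooth and Fredholm of index zero. It is proper, by the maximum principle and elliptic estimates. By the Sard–Smale theorem it has arbitrarily small regular values $f$. For such $f$, the functional
$$J(u)=E_\varepsilon(u)-\int_Mfu$$
has finitely many critical points, all nondegenerate. It satisfies (1).

Choose $f$ so small that $\sup|f|\le\varepsilon$ and the following holds. For each critical point $u$ of $J$ of index $k\le1$, some critical point $u'$ of $E_\varepsilon$ of index at most $k$ satisfies
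$$\sup|u-u'|+|J(u)-E_\varepsilon(u')|\le\varepsilon.\tag{7}$$
This is possible by properness and lower semicontinuity of the index as $f\to0$. Since $|u'|\le1$, we have $|u|\le1+\varepsilon$.

Distinct critical points $a\le b$ of $J$ satisfy $a<b$ everywhere, by the strong maximum principle. For such a pair write $[a,b]=\{u\in H^1:a\le u\le b\}$. We need the following observation.

> $(*)$ Every $L^1$-local minimiser of $J$ on $[a,b]$ is a critical point of $J$, and it is not an unstable endpoint of $[a,b]$.

The first assertion is the standard sub- and supersolution argument [St, proof of Theorem I.2.4]. For the second, move an unstable endpoint into $[a,b]$ along its first eigenfunction, which has constant sign. This lowers $J$.

**Step 2: flowing a monotone path.** Take a monotone path from $-1$ to $1$ with $E_\varepsilon\le L'$, where $L'<L$ is independent of $\varepsilon$. Smooth it by the heat semigroup for a short time, and then approximate it by a polygonal path. For small $\varepsilon$ this gives a monotone piecewise linear path $\zeta:[0,1]\to H^2(M)$ from $-1$ to $1$ with $J<L$.

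The negative $L^2$-gradient flow of $J$ is a smooth global semiflow on $H^2(M)$, and it preserves order by the comparison principle. Every orbit converges in $H^2$, hence uniformly, to a critical point. The basin of a stable critical point is open. The set of initial data converging to a critical point of index $k$ is a countable union of $C^1$ submanifolds of codimension $k$. (These are preimages of the local stable manifold under the time-$\tau$ maps, whose derivatives have dense range. See [He, §§5.2, 6.1, 7.3].)

Let $\mathcal N$ be one of these submanifolds, with $k\ge2$. On each linear segment of $\zeta$, the map $(t,y)\mapsto y-\zeta(t)$, $y\in\mathcal N$, is Fredholm of index $1-k<0$. By Sard–Smale its image is meagre. So, after adding a small generic $h\in H^2$ to the whole path, every $\zeta(t)$ flows to a critical point $\omega(t)$ of index at most 1. The path remains monotone, with $J<L$.

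The function $\omega(t)$ is nondecreasing in $t$. It therefore takes finitely many values $w_0<\dots<w_m$, on consecutive intervals, some of which may be points. All these values have $J<L$. For small $\varepsilon$ the sets $\{u\le-\frac12\}$ and $\{u\ge\frac12\}$ are invariant under the flow, so $w_0\le-\frac12$ and $w_m\ge\frac12$.

Any two consecutive values $a<b$ have the following properties.

*(i) The only critical points in $[a,b]$ are $a$ and $b$.* Suppose $z$ is another, so $a<z<b$. Let $t_*$ be the common endpoint of the two parameter intervals. If $\omega(t_*)=b$, then at some finite time the orbit of $\zeta(t_*)$ lies strictly above $z$. The same holds for $t$ slightly less than $t_*$. Hence $a\ge z$, a contradiction. The case $\omega(t_*)=a$ is symmetric.

*(ii) Exactly one of $a,b$ is stable.* If both were stable, the two adjacent parameter intervals would both be open in $[0,1]$, which is impossible. If both were unstable, a minimiser of $J$ on $[a,b]$ would be a third critical point by $(*)$.

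**Step 3: the limit.** Carry out Steps 1 and 2 for a sequence $\varepsilon_i\to0$, with functionals $J_i$. By (7) and (F2), there are $\delta_i\to0$ such that each value $w$ in the $i$-th chain satisfies
$$\|w-\chi_\Omega\|_{L^1}+|J_i(w)-P(\Omega)|\le\delta_i$$
for some $\Omega\in\mathcal D$, which is stable if $w$ is stable. Since $\mathcal D$ is finite, for large $i$ this $\Omega$ is unique and is nondecreasing along the chain. It equals $\varnothing$ for $w_0$ and $M$ for $w_m$.

Delete repetitions and pass to a subsequence. We obtain a fixed chain $\varnothing=\Omega_0\subsetneq\dots\subsetneq\Omega_p=M$.

Fix $k$ and put $X=\Omega_{k-1}$, $Y=\Omega_k$. There are consecutive values $a_i<b_i$ with
$$a_i\to\chi_X,\qquad b_i\to\chi_Y,\qquad J_i(a_i)\to P(X),\qquad J_i(b_i)\to P(Y).$$
By (ii), we may assume along a subsequence that $a_i$ is stable and $b_i$ is unstable, the opposite case being symmetric. Then $X$ is stable. It remains to exclude a stable minimal domain $Z$ with $X\subsetneq Z\subseteq Y$.

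Suppose $Z$ exists. Take $\delta<\|\chi_Z-\chi_X\|_{L^1}$ as in (F4), and take $z_i\to\chi_Z$ as in (F1). Since $z_i\wedge a_i\to\chi_X$, (1) and (F1) give
$$\limsup J_i(z_i\vee a_i)\le P(Z)+P(X)-P(X)=P(Z).$$
In the same way, $z_i'=(z_i\vee a_i)\wedge b_i$ satisfies $\limsup J_i(z_i')\le P(Z)$. Also $z_i'\in[a_i,b_i]$ and $z_i'\to\chi_Z$.

Let $y_i$ minimise $J_i$ on $\{u\in[a_i,b_i]:\|u-\chi_Z\|_{L^1}\le\delta\}$. Then $\limsup J_i(y_i)\le P(Z)$, so (F1) and (F4) force $y_i\to\chi_Z$. For large $i$, therefore, $y_i$ is a local minimiser on $[a_i,b_i]$, and $y_i\ne a_i$. By $(*)$, it is a critical point different from $b_i$. This contradicts (i). ∎

## 5. From minimal surfaces to a Heegaard splitting

A *compression body* $C$ is obtained from $\Sigma\times[0,1]$, with $\Sigma$ closed, connected and orientable, by attaching 2-handles along $\Sigma\times\{0\}$ and capping the resulting spheres with balls. We write $\partial_+C=\Sigma\times\{1\}$ and $\partial_-C=\partial C\setminus\partial_+C$. Handlebodies and products are allowed. Cutting along a one-sided surface produces its two-sided double cover as a boundary component.

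Suppose now that the bumpy metric $g$ has negative curvature, and take the chain of Proposition 4.1. By the strong maximum principle, any two components of the surfaces $\partial\Omega_k$ are equal or disjoint. Hence $N_k=\overline{\Omega_k\setminus\Omega_{k-1}}$ is a compact manifold with minimal boundary. One of $\Omega_{k-1},\Omega_k$ has index 0 and the other has index 1. So $\partial N_k$ has exactly one unstable component $\Sigma_k$, which has index 1 and area at most $L$.

**Lemma 5.1.** The interior of $N_k$ contains a closed embedded minimal surface $S_k$ (possibly empty, disconnected or one-sided) such that $N_k$ cut along $S_k$ is a compression body $C_k$ with $\partial_+C_k=\Sigma_k$. Moreover, $\partial_-C_k$ is stable and has area at most $L$.

*Proof.* Put $X=\Omega_{k-1}$, $Y=\Omega_k$ and $\Sigma=\Sigma_k$. Passing to closures of complements if necessary, assume $X$ is stable. Let $N$ be the component of $N_k$ containing $\Sigma$.

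The manifold $N$ is irreducible. Indeed, a sphere in $N$ bounds a ball in $M$. This ball contains no component of $\partial N$, because the universal cover of $(M,g)$ contains no closed minimal surface. So the ball lies in $N$.

Compress $\Sigma$ into $N$ as far as possible, and fill spheres with balls. This gives a compression body $C^0\subset N$ with $\partial_+C^0=\Sigma$ such that each component of $F=\partial_-C^0$ is incompressible in $N$.

Minimise area in the isotopy class of $F$, with $\partial N$ as a barrier. By Meeks–Simon–Yau [MSY, Theorem 1, Remark 3.27 and §6], there is a closed embedded minimal surface $S'\subset N$ with these properties:

- Each component of $S'$ lies in $\partial N$ or in the interior of $N$.
- $F$ is isotopic to a union of parallel copies of the two-sided components of $S'$ and boundaries of thin neighbourhoods of its one-sided components. Every component of $S'$ occurs.
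- The two-sided components of $S'$, and the double covers of its one-sided components, are stable.

The third property holds because otherwise pushing the copies along a positive first eigenfunction would give area below the infimum. In particular $\Sigma\not\subset S'$. If $F$ is empty, take $S'$ empty.

Let $S_k=S'\cap\operatorname{int}N$. Cut $N$ along $S_k$, and let $C$ be the component containing $\Sigma$. After the isotopy, $C$ differs from $C^0$ only by collars. So $C$ is a compression body with $\partial_+C=\Sigma$ and $\partial_-C$ stable.

Next, minimise area among surfaces in $C$ that cobound a region with $\Sigma$, working with sets of finite perimeter. Since $\partial C$ is minimal, standard regularity and the maximum principle give a smooth stable minimiser $R$, possibly empty. Each component of $R$ is interior or is a component of $\partial C$. Since $\Sigma$ is unstable, $\operatorname{area}R<\operatorname{area}\Sigma$. Thus $R$ is disjoint from $\Sigma$, and $R\cup\Sigma$ bounds a compact region $C'\subseteq C$.

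Remove the image of $C'$ from $Y$, and let $Z$ be the closure of what remains. Then $X\subseteq Z\subseteq Y$. Each component of $\partial Z$ is a component of $\partial Y\setminus\Sigma$ or a two-sided component of the image of $R$. So $Z$ is a stable minimal domain, and Proposition 4.1 gives $Z=X$.

Hence $C'$ maps onto $N_k$. It follows that $C'=C$, that $C$ is all of $N_k$ cut along $S_k$, and that $\partial_-C=R$. ∎

The next lemma is classical; compare [YY, MR].

**Lemma 5.2.** Let $\Sigma$ be a closed, connected, orientable, two-sided immersed minimal surface of genus $h$ in a 3-manifold with sectional curvature at least $-\kappa$.

1. If $\Sigma$ is stable, then $\kappa\operatorname{area}\Sigma\ge2\pi(h-1)$.
2. If $\Sigma$ has index 1, then $\kappa\operatorname{area}\Sigma\ge2\pi(\lfloor h/2\rfloor-2)$.

*Proof.* The second variation of area is $\int_\Sigma(|\nabla\phi|^2-q\phi^2)$, where $q=|\mathrm{II}|^2+\operatorname{Ric}(\nu,\nu)$. The Gauss equation gives $q\ge-2K_\Sigma-4\kappa$. By Gauss–Bonnet,
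$$\int_\Sigma q\ge8\pi(h-1)-4\kappa\operatorname{area}\Sigma.$$
Taking $\phi=1$ proves part 1.

For part 2, choose a nonconstant holomorphic map $\Sigma\to S^2$ of degree $d\le\lfloor(h+3)/2\rfloor$, which exists on every Riemann surface of genus $h$. By Hersch's lemma, after composing with a Möbius transformation, its three coordinate functions are orthogonal to the positive first Jacobi eigenfunction. Each then has nonnegative second variation. Summing gives $\int_\Sigma q\le8\pi d$. Finally, $h-1-\lfloor(h+3)/2\rfloor=\lfloor h/2\rfloor-2$. ∎

For a compact connected orientable 3-manifold $Q$, define $\operatorname{Hg}(Q)$ by first capping its boundary spheres with balls, and then taking the least genus of a surface dividing it into two compression bodies. Any partition of the boundary components is allowed. We use two standard properties.

**(H1)** Attaching a 2-handle along an essential curve in $\partial Q$ does not increase $\operatorname{Hg}$. The same Heegaard surface still works.

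**(H2)** If $\partial Q$ is compressible, there is a compressing disc such that each component of $Q$ cut along it has Heegaard genus at most $\operatorname{Hg}(Q)$. This is Haken's lemma for discs, due to Casson and Gordon [CG, Lemma 1.1]. The disc can be chosen to meet a given Heegaard surface in one circle, and compressing along that circle gives Heegaard surfaces for the resulting components.

**Lemma 5.3.** Suppose $M$ has no incompressible surface of genus at most $n$. Let $F\subset M$ be a closed orientable embedded surface whose components have genus at most $n$. If every piece of $M$ cut along $F$ has Heegaard genus at most $h$, then $\operatorname{Hg}(M)\le h$.

*Proof.* Every component of $F$ separates $M$. Otherwise, repeated compression would give a nonseparating sphere or an incompressible surface of genus at most $n$.

Induct on the sum of the squares of the genera of the components of $F$. If the sum is zero, $M$ is the connected sum of the capped pieces. Since $M$ is irreducible, it is homeomorphic to one of them, and we are done.

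Otherwise some component of $F$ is compressible in $M$. By an innermost disc argument, some piece $Q$ has compressible boundary. Choose a disc in $Q$ as in (H2), and compress $F$ along it. This cuts $Q$ along the disc, attaches a 2-handle to one adjacent piece, and leaves all other pieces unchanged. By (H1) and (H2), every new piece has Heegaard genus at most $h$. The components of the new surface still have genus at most $n$, and the sum of squares has decreased. ∎

*Proof of Proposition 2.2.* Choose a bumpy metric $g$ close to the hyperbolic metric, and numbers $\kappa,L$, such that the sectional curvatures of $g$ lie in $[-\kappa,0)$ and
$$w(M,g)<L,\qquad\kappa L<2\pi n.$$
By Lemma 5.2, a connected two-sided minimal surface of area at most $L$ has genus at most $n$ if it is stable, and at most $2n+3$ if it has index 1.

Apply Proposition 4.1 and Lemma 5.1. Cutting $M$ along all the surfaces $\partial\Omega_k$ and $S_k$ gives the compression bodies $C_1,\dots,C_p$. The only unstable boundary component of $C_k$ is $\partial_+C_k$. Regluing along the unstable surfaces therefore joins the $C_k$ in pairs along their positive boundaries. Each resulting piece has a Heegaard surface of genus at most $2n+3$ and boundary components of genus at most $n$.

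Let $F$ consist of the stable components of the $\partial\Omega_k$, the two-sided components of the $S_k$, and the boundaries of thin neighbourhoods of the one-sided components of the $S_k$. All components of $F$ have genus at most $n$.

The pieces of $M$ cut along $F$ are those just described, together with twisted $I$-bundles. A twisted $I$-bundle with boundary of genus $h\le n$ has Heegaard genus at most $h+1$, since removing a neighbourhood of a fibre leaves a handlebody of genus $h+1$. Lemma 5.3 now gives $\operatorname{Hg}(M)\le2n+3$. ∎

This completes the proof of Theorem B.

## 6. Proofs of Theorem A and Corollary C

We use three known results.

**(a)** [DS1, Theorem 1.3] If $M$ contains an incompressible surface of genus 2 or 3 and $\operatorname{Hg}(M)\ge8$, then $\operatorname{vol}M>6.89$.

**(b)** [DS2, the proposition stated in §1, with $k=4$] If $\dim H_1(M;\mathbb F_2)\ge8$ and $\pi_1(M)$ is not 4-free, then $\operatorname{vol}M>2V_{\rm oct}$.

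**(c)** [GS, Proposition 13.2 and the proof of Proposition 13.3, using AST] If $M$ contains an incompressible surface of genus $h$ but none of genus 2, and $\operatorname{Hg}(M)>2h+1$, then $\operatorname{vol}M\ge2V_{\rm oct}$.

*Proof of Theorem A.* Since $M$ contains no incompressible torus, part 1 is Theorem B with $n=1$.

Suppose part 2 or part 3 fails for $M$. Then $\operatorname{Hg}(M)\ge8$, and Theorem B, with $n=2$ or $n=3$ respectively, gives an incompressible surface of genus 2 or 3. This contradicts (a).

For part 4, suppose $\operatorname{vol}M<2V_{\rm oct}$ and $\dim H_1(M;\mathbb F_2)\ge10$. Then $\operatorname{Hg}(M)\ge10$. As $2V_{\rm oct}<3\pi$, Theorem B gives an incompressible surface of genus 2 or 3. If there is one of genus 2, then $\pi_1(M)$ is not 4-free, contradicting (b). Otherwise (c), with $h=3$, gives a contradiction. ∎

*Proof of Corollary C.* For part 1, let $n$ be least with $\operatorname{vol}M\le V_n$, and put $V_0=0$. The definition of $V_n$ gives $2n+3<\frac2\pi V_{n-1}+6$ for all $n\ge1$. By Theorem B,
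$$\operatorname{Hg}(M)\le2n+3<\tfrac2\pi\operatorname{vol}M+6.$$

For part 2, $\pi_1(M)$ is not free, so its rank exceeds $2n+3$. Hence $\operatorname{Hg}(M)>2n+3$. An incompressible surface of genus at most $n$ would give a non-free subgroup of rank at most $2n$, so there is none. Theorem B gives $\operatorname{vol}M>V_n$. ∎
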